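\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Osc}{Osc}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Cinf}{\mathcal{C}_p^{\infty}}

\title{Limit of the chemical-distance ball when approaching criticality in 2D percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Large balls for the graph distance on the infinite cluster of supercritical site percolation on the triangular lattice have a deterministic limit shape $\mathcal{B}_p$. We prove that $\mathcal{B}_p$, suitably rescaled, converges to a Euclidean disk as $p\downarrow p_c$. This proves a conjecture of Benjamini for this lattice. We also find the asymptotics of the time constant. In particular, it equals $(p-p_c)^{-4(\beta-1)/3+o(1)}$, where $\beta$ is the chemical distance exponent at criticality. The main step is to show that the near-critical chemical distance has a unique, rotationally invariant scaling limit. The inputs are the critical scaling limit of \DJ ankovi\'c, Markering, Miller and Yuan and the near-critical crossing limit of Garban, Pete and Schramm.
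\end{abstract}

\noindent\textbf{Keywords:} percolation; chemical distance; shape theorem; near-critical scaling limit.\\
\textbf{MSC:} 60K35; 82B43.

\section{Introduction}
\subsection{The model and main result}
The graph distance inside an open percolation cluster is called the chemical distance. In the supercritical phase it is approximated at large scales by a norm, which retains information about the lattice: on the triangular lattice with $p=1$ its unit ball is a hexagon. Benjamini \cite{Ben10,Ben13} conjectured that this ball becomes round as $p$ decreases to the critical point. The problem was raised again in \cite{DC13,Yao23,Yao26}, in connection with site percolation on the triangular lattice. We solve it for that model.

Let $\TT$ be the triangular lattice, with site set $V=\ZZ+e^{i\pi/3}\ZZ\subset\CC$ and edges of length one. Attach independent uniform labels $U_v\in[0,1]$ to the sites and put $\omega_p:=\{v:U_v\le p\}$. Sites and paths in $\omega_p$ are called \textbf{$p$-open}. For $p=p_c=1/2$ we call them \textbf{critical}. We write $B(z,r)$ for the closed Euclidean disk, $\diam$ for Euclidean diameter, and $|\gamma|$ for the number of distinct sites of a path $\gamma$. The \textbf{chemical distance} $D_p(x,y)$ is the least number of steps of a $p$-open path from $x$ to $y$, and is infinite if there is no such path.

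For $p>p_c$, let $\Cinf$ be the infinite cluster. Let $\widetilde x$ be its nearest site to $x\in\CC$, with ties broken by a translation-invariant rule. There is a norm $\mu_p$, the \textbf{time constant}, such that
\begin{equation}\label{e:mu}
\lim_{k\to\infty}\frac{D_p(\widetilde 0,\widetilde{kx})}{k}=\mu_p(x)\qquad\mbox{a.s.\ and in }L^1.
\end{equation}
On $\{0\in\Cinf\}$, the sets $k^{-1}\{v:D_p(0,v)\le k\}$ converge a.s.\ in the Hausdorff metric to the \textbf{limit shape} $\mathcal B_p:=\{x:\mu_p(x)\le1\}$. See \cite{AP96,GM04,CT16}, whose arguments for $\ZZ^d$ apply to $\TT$.

Two normalizations enter our result. Let $\alpha_4(n)$ be the critical probability of four alternating arms from a site to distance $n$, as in \cite{GPS18}. The \textbf{correlation length} is
\[
L(p):=\min\{n\in\mathbb N:(p-p_c)n^2\alpha_4(n)\ge1\}.
\]
It is comparable to the length defined by box crossings \cite{Kes87,Nol08}, and $L(p)=(p-p_c)^{-4/3+o(1)}$ \cite{SW01}. Let $q(n)$ be the normalizing sequence for the critical chemical distance from \cite{DMMY}; see Theorem \ref{t:crit}. It has the order of the length of the shortest critical crossing of a box of side $n$, and $q(n)=n^{\beta+o(1)}$. The value of the \textbf{chemical distance exponent} $\beta$ is unknown; simulations suggest $\beta\approx1.13$.

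\begin{theorem}[Main result]\label{t:main}
For site percolation on $\TT$ there is a constant $\nu\in(0,\infty)$ such that
\[
\lim_{p\downarrow p_c}\frac{L(p)}{q(L(p))}\,\mu_p(u)=\nu\qquad\mbox{uniformly in }|u|=1.
\]
Consequently $\frac{q(L(p))}{L(p)}\mathcal B_p$ converges in the Hausdorff metric to the disk $B(0,1/\nu)$, and
\[
\mu_p(u)=(p-p_c)^{-\frac43(\beta-1)+o(1)}\qquad\mbox{for }|u|=1.
\]
\end{theorem}

We deduce this from a scaling limit for the near-critical chemical distance. Encode the rescaled distance by its epigraph
\[
\cS_{p,n}:=\{(x/n,y/n,t):\ x,y\in V,\ D_p(x,y)\le t\,q(n)\}\subset\CC\times\CC\times[0,\infty).
\]
The closed subsets of $\CC\times\CC\times[0,\infty)$ form a compact metrizable space under the Fell topology. In it, $S_n\to S$ means that each point of $S$ is a limit of points of $S_n$, and each subsequential limit of points of $S_n$ lies in $S$.

\begin{theorem}[Near-critical chemical distance]\label{t:limit}
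As $p\downarrow p_c$, the set $\cS_{p,L(p)}$ converges in law to a random closed set $\cS$. Its law is invariant under rotations of the plane, and a.s.\ it contains no point $(x,y,0)$ with $x\ne y$.
\end{theorem}

\emph{Idea of the proofs.} Near-critical scaling limits are singular with respect to the critical one \cite{NW09}, so the critical metric cannot be carried over by absolute continuity. Moreover, the sites of $\omega_p\setminus\omega_{p_c}$ create shortcuts at every scale, and most of these are invisible in the crossing limit. We remove these sites from a path one at a time, in decreasing order of their labels. The resulting detours reach scale $\rho L(p)$ only in a set of boxes of density $O(\rho^{1/2})$. Away from such boxes, a $p$-open path can be replaced by a critical path of almost the same length. The remaining boxes contribute little length, and the crossing limit records how they are traversed. So the limiting distance is determined by the critical metric and the near-critical crossings, and inherits their rotational invariance. A block argument then exchanges the limit $p\downarrow p_c$ with the limit in \eqref{e:mu}.

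\subsection{Ingredients from critical and near-critical percolation}
From now on $p>p_c$ is close enough to $p_c$, and $L=L(p)$. Constants $c,C>0$ may change from line to line. They do not depend on $p$, on positions or on scales.

Let $N(z,r)$ be the maximal number of disjoint $p$-open paths in $B(z,2r)$ from $B(z,r)$ to the complement of $B(z,2r-1)$. Let $\cO(z,R)$ be the event that $\Cinf$ contains a circuit in $B(z,2R)$ surrounding $B(z,R)$. The following estimates are standard consequences of near-critical RSW theory, the BK inequality, Kesten's stability of arm probabilities and the four-arm exponent $5/4$; see \cite{Kes87,Nol08,SW01}. For $1\le r\le R\le L$ and $t\in[p_c,p]$,
\begin{gather}
\PP(\omega_t\mbox{ has four alternating arms across }B(z,R)\setminus B(z,r))\le C\frac{\alpha_4(R)}{\alpha_4(r)}\le C(r/R)^{9/8},\label{e:four}\\
(p-p_c)r^2\alpha_4(r)\le C(r/L)^{1/2},\label{e:piv}\\
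\PP(N(z,r)\ge j)\le Ce^{-cj}.\label{e:N}
\end{gather}
For $R\ge L$,
\begin{equation}\label{e:O}
\PP(\cO(z,R))\ge1-Ce^{-cR/L}.
\end{equation}

A \textbf{quad} is a homeomorphism from $[0,1]^2$ into $\CC$. Following \cite{SS11}, we identify a configuration with the set of quads that it crosses. This is a point of a compact metrizable space $\mathcal H$. We need two properties of convergence $\eta_n\to\eta$ in $\mathcal H$, both immediate from the definition of its topology. A quad which belongs to infinitely many $\eta_n$ belongs to $\eta$. Each quad of $\eta$ is a uniform limit of quads $Q_n\in\eta_n$.

\begin{theorem}[Garban, Pete and Schramm; Theorem 1.5 and Sections 9--10 in \cite{GPS18}]\label{t:GPS}
As $p\downarrow p_c$, the pair $(L^{-1}\omega_{p_c},L^{-1}\omega_p)$ converges in law in $\mathcal H^2$ to a pair $(\omega^0,\omega)$ whose joint law is rotationally invariant.
\end{theorem}

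In the parametrization of \cite{GPS18} these are the configurations at $\lambda=0$ and $\lambda=2+o(1)$, because $1\le(p-p_c)L^2\alpha_4(L)\le L^2/(L-1)^2$. The limiting process has no fixed discontinuity, so the $o(1)$ has no effect.

The \textbf{gaskets} of the nested conformal loop ensemble $\mathrm{CLE}_6$ are the scaling limits of critical clusters. Each is a compact space with a continuous map to $\CC$. Metric spaces with maps to $\CC$ converge in the \textbf{GHf sense} if there are correspondences with the limit along which both the distances and the maps converge uniformly.

\begin{theorem}[Miller and Yuan \cite{MY}; \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY}]\label{t:crit}
The interior gaskets of a nested $\mathrm{CLE}_6$ $\Gamma$, in the plane or in a simply connected domain, carry a geodesic metric $\mathfrak d$ which is a measurable function of $\Gamma$. Its internal metric in an open set is a function of the restriction of $\Gamma$ to that set, and this function does not depend on the domain. There is $\beta\in[1,4/3]$ such that a map $z\mapsto\lambda z+b$, with $\lambda\in\CC\setminus\{0\}$, multiplies $\mathfrak d$ by $|\lambda|^\beta$.

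Moreover, there is a sequence $q(n)=n^{\beta+o(1)}$ with the following property. For critical percolation on $n^{-1}\TT$ in the unit lattice rhombus and each $m$, the cluster with the $m$-th largest diameter, with its graph distance divided by $q(n)$, converges in law in the GHf sense to the corresponding gasket with the metric $\mathfrak d$. This holds jointly with the convergence of the cluster boundaries to $\Gamma$.
\end{theorem}

The second paragraph is Theorem 1.1 and Corollary 1.2 of \cite{DMMY}. We state it jointly with the loops because we need this form. It is the form given by the proof, which identifies every subsequential limit with the metric $\mathfrak d$ of the limiting $\mathrm{CLE}_6$ \cite[Section 8]{DMMY}. We may assume $q\ge1$. Only the following consequences will be used.

\begin{corollary}\label{c:crit}
\begin{enumerate}[(i)]
\item Given $K,\epsilon>0$, there is $s>0$ such that for all $n,z$, with probability at least $1-\epsilon$, we have $D_{p_c}(x,y)>sq(n)$ whenever $x\in B(z,Kn)$ and $|x-y|\ge n/K$.
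\item Given $K,s,\epsilon>0$, there is $J$ such that for all $n,z$, with probability at least $1-\epsilon$, the sites of $B(z,Kn)$ in critical clusters of diameter at least $n/K$ are covered by $J$ sets of $D_{p_c}$-diameter at most $sq(n)$.
\item We have $q(2n)/q(n)\to2^\beta$, and $c\le q(R)/q(r)\le C$ for $r\le R\le 2r$. In particular,
\begin{equation}\label{e:q}
c(R/r)^{9/10}\le q(R)/q(r)\le C(R/r)^2\qquad\mbox{for all integers }1\le r\le R.
\end{equation}
\item There is a measurable map $\Psi$ such that $(n^{-1}\omega_{p_c},\cS_{p_c,n})$ converges in law to $(\omega^0,\Psi(\omega^0))$. The law of this pair is rotationally invariant.
\end{enumerate}
\end{corollary}

\begin{proof}
Fix $k\in\mathbb N$, apply Theorem \ref{t:crit} with mesh $1/(kn)$, and dilate by $k$. Then the clusters of mesh $1/n$ in a centered rhombus of side $k$, with graph distances multiplied by $k^\beta/q(kn)$, converge to gaskets with the metric $\mathfrak d$. In this normalization, the chemical diameter of the largest cluster contained in $B(0,1/4)$ has a limit law on $(0,\infty)$. By locality this law does not depend on $k$. Hence $q(kn)/q(n)\to k^\beta$.

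By RSW, a given disk is surrounded by a closed circuit in the rhombus with probability tending to one as $k\to\infty$, uniformly in $n$. The number of clusters meeting the disk with diameter above a given value is tight. By locality, these clusters of the whole-plane model, with the metric $D_{p_c}/q(n)$, therefore converge jointly with the loops to the corresponding whole-plane gaskets. Continuity of the maps to $\CC$ gives (i), and compactness gives (ii).

It also follows that $\cS_{p_c,n}$ converges, jointly with the loops, to the union of $\{(x,x,t):x\in\CC,\,t\ge0\}$ and the images of the epigraphs of $\mathfrak d$ on the open gaskets. The loop limit and the crossing limit $\omega^0$ determine each other, and their joint law is rotationally invariant; see \cite{CN06}, \cite[Section 2.3]{GPS13} and \cite[Theorem 6.10]{HS23}, applied in increasing disks. Since rotations preserve $\mathfrak d$, we get (iv).

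Finally, $B(0,4r)\setminus B(0,2r)$ has a critical crossing with probability at least $c$. By (i) and (ii), off an event of probability $c/2$ the shortest one has length comparable to both $q(r)$ and $q(R)$. This completes (iii).
\end{proof}

\subsection{Related work and an open problem}
Several other shapes are known to become round at criticality.
\begin{itemize}
\item On $\TT$, Duminil-Copin \cite{DC13} treated the subcritical Wulff crystal. Yao treated the limit shape of Bernoulli first-passage percolation \cite{Yao22} and the isoperimetric Wulff crystal \cite{Yao23}. Manolescu and Mohanarangan \cite{MM26} treated the self-dual random-cluster model as its cluster weight decreases to $4$. These shapes are defined through connectivity, and do not involve the length of open paths.
\item Yao \cite{Yao26} recently constructed the near-critical loop ensemble. He lists a near-critical limit of the chemical distance as expected, and Benjamini's conjecture as a possible application. We do not use that construction.
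\end{itemize}
Continuity of $\mu_p$ for $p>p_c$ on $\ZZ^d$ is proved in \cite{GMPT17}. For near-critical metric exponents in high dimensions, see \cite{GHL26}.

Our method borrows several ideas. Sorting sites by the scale of their four arms comes from \cite{GPS18}. The recursion in Lemma \ref{l:bad} is modeled on Gou\'er\'e's argument for the Boolean model \cite{Gou08}. Lemma \ref{l:animal} is a known type of lattice animal bound \cite{Mar02}. The block argument in Section \ref{s:main} is in the tradition of \cite{GK84,Yao22}.

The conjecture for bond percolation on $\ZZ^2$ is not settled here. Our proof would need analogs of Theorems \ref{t:GPS} and \ref{t:crit} for that model.

\subsection{Outline}
Section \ref{s:tools} introduces two tools for bounding lengths. In Section \ref{s:remove} we replace near-critical paths by critical ones. Theorem \ref{t:limit} is proved in Section \ref{s:limit} and Theorem \ref{t:main} in Section \ref{s:main}.

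\section{Cells and shortcuts}\label{s:tools}
A \textbf{scale} is a number in $\{1,2,4,\ldots\}$. For real $r\ge1$, an \textbf{$r$-cell} is a square $z+[-r/2,r/2)^2$ with $z\in r\ZZ^2$. We identify it with its center $z$. Cells are adjacent if their closures meet. The $r$-cells containing a site of a path $\gamma$ form a connected set, whose size we denote by $n_r(\gamma)$.

\subsection{Counting cells along a path}
\begin{lemma}\label{l:animal}
Suppose that each $r$-cell $z$ is marked with probability at most $b>0$, according to the labels in $B(z,4r)$. Fix a cell $z_0$ and $m\ge1$. With probability at least $1-2e^{-m}$, every finite connected set $A\ni z_0$ of cells contains at most $C_0(\sqrt b\,|A|+m)$ marked cells, where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Index the cells by $\ZZ^2$. Cells in one residue class modulo $9$ are marked independently. Put $\lambda=C_1\sqrt b$ with $C_1$ large. We may assume $\lambda\le1$, since otherwise the claim is trivial. Let
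\[
W:=\sum_{j\ge0}\ \sum_{z_1,\ldots,z_j}\exp\Big(j-\lambda\sum_{i=1}^j\|z_i-z_{i-1}\|_\infty\Big),
\]
where $z_1,\ldots,z_j$ range over distinct marked cells of a common class. Then $\EE W\le\sum_j(Cb/\lambda^2)^j\le2$, so $W\le e^m$ with probability at least $1-2e^{-m}$. Suppose that $A$ has $j$ marked cells in one class. Order them along a depth-first tour of a spanning tree of $A$ rooted at $z_0$. The corresponding term of $W$ is at least $e^{j-2\lambda|A|}$, so $j\le2\lambda|A|+m$. Now sum over the $81$ classes.
\end{proof}

Put $\epsilon_0:=(2C_0)^{-2}$. Fix $s_0>0$ so that Corollary \ref{c:crit}(i) holds with $K=10$, $\epsilon=\epsilon_0/2$ and $s=4s_0$. For $t\in\{p_c,p\}$ and a scale $r$, call $(z,r)$ \textbf{$t$-fast} if $B(z,4r)$ contains a $t$-open path $\gamma$ with $\diam\gamma\ge r$ and $|\gamma|\le s_0q(r)$.

\begin{lemma}\label{l:count}
Suppose that $\PP((z,r)\mbox{ is $t$-fast})\le\epsilon_0$ for all $z$. This holds at every scale if $t=p_c$. Then for each cell $z_0$ and $m\ge1$, with probability at least $1-2e^{-m}$, every $t$-open path $\gamma$ meeting $z_0$ satisfies
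\[
n_r(\gamma)\le C\big(|\gamma|/q(r)+m\big).
\]
\end{lemma}

\begin{proof}
We may assume $\diam\gamma\ge2r$. By Lemma \ref{l:animal}, at least $n_r(\gamma)/2-C_0m$ of the cells met by $\gamma$ are not fast. For each such cell $z$, the disk $B(z,4r)$ contains a subpath of diameter at least $r$, hence at least $s_0q(r)$ sites of $\gamma$. Each site lies in a bounded number of these disks.
\end{proof}

\subsection{The shortcut cost}
A path may pass through a disk many times. The next definition accounts for all the passages at once.

For a set $\eta\subset V$ of open sites, put $\eta^{z,r}:=\eta\cup(V\setminus B(z,4r))$. The \textbf{shortcut cost} $Y(z,r;\eta)$ is the least $m$ with the following property. For every path $\sigma$ lying in a cluster of $\eta^{z,r}$ of diameter greater than $4r$, there is $H\subset\eta\cap B(z,4r)$ with $|H|\le m$ such that $(\sigma\setminus B(z,r))\cup H$ contains a path with the same endpoints as $\sigma$.

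The cost depends only on $\eta\cap B(z,4r)$. Taking $H=\sigma\cap B(z,r)$ shows that it is at most $Cr^2$. Write $Y_t(z,r):=Y(z,r;\omega_t)$.

\begin{lemma}\label{l:short}
Let $\sigma$ be a path in $\eta$. Let $\mathcal I$ be a finite set of pairs $(z,r)$ such that the cluster of $\sigma$ has diameter greater than $4r$ for each of them. Then there are sets $H_{z,r}\subset\eta\cap B(z,4r)$ with $|H_{z,r}|\le Y(z,r;\eta)$ such that
\[
\Big(\sigma\setminus\bigcup_{\mathcal I}B(z,r)\Big)\cup\bigcup_{\mathcal I}H_{z,r}
\]
contains a path with the same endpoints as $\sigma$.
\end{lemma}

\begin{proof}
Apply the definition to the pairs one after another. The path always stays in the same cluster of $\eta$.
\end{proof}

\begin{lemma}\label{l:tight}
The variables $Y_{p_c}(z,r)/q(r)$, indexed by $z\in\CC$ and scales $r$, form a tight family.
\end{lemma}

\begin{proof}
Work on the events in Corollary \ref{c:crit}(i) and (ii), with $K=1$, $n=r$ and the same $s$. Let $\sigma$ be as in the definition of $Y_{p_c}(z,r)$. Each site of $\sigma\cap B(z,r)$ is in a critical cluster of diameter at least $r$, so it belongs to one of the $J$ sets. Follow $\sigma$. On meeting a site of $B(z,r)$, go along a critical geodesic to the last visit of $\sigma$ to the corresponding set, and continue with the next site of $\sigma$. Each set is used at most once. Each geodesic has at most $sq(r)$ steps, so by (i) it stays in $B(z,2r)$. Hence $Y_{p_c}(z,r)\le J(sq(r)+1)$.
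\end{proof}

\section{From near-critical paths to critical paths}\label{s:remove}
\subsection{Zones of sprinkled sites}
Call $v$ \textbf{sprinkled} if $p_c<U_v\le p$, and put $\eta_v:=\{w:U_w<U_v\}$. For a scale $r\ge2$, call $v$ \textbf{$r$-important} if two distinct components of $\eta_v\cap B(v,r)$ are adjacent to $v$ and are not contained in $B(v,r-1)$. Let $R_v\le\infty$ be the least scale $r\ge2$ at which $v$ is not $r$-important. Importance produces four alternating arms. Conditioning on $U_v$ and using \eqref{e:four} and \eqref{e:piv}, we get for scales $2\le r\le L$
\begin{equation}\label{e:Rv}
\PP(v\mbox{ is sprinkled},\ R_v>r)\le C(p-p_c)\alpha_4(r)\le Cr^{-2}(r/L)^{1/2}.
\end{equation}

The \textbf{zone} $Z(v)$ of a sprinkled site is the smallest set of sites which contains $v$, and which contains $V\cap B(w,R_w)$ whenever it contains a sprinkled site $w$. Thus $Z(w)\subset Z(v)$ for sprinkled $w\in Z(v)$. For a scale $r$, an $r$-cell is \textbf{bad} if it contains a sprinkled site $v$ with $Z(v)\not\subset B(v,r)$.

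\begin{lemma}\label{l:bad}
Whether an $r$-cell $z$ is bad depends only on the labels in $B(z,3r)$. For $r\le L$ it is bad with probability at most $C(r/L)^{1/2}$.
\end{lemma}

\begin{proof}
We have $Z(v)\not\subset B(v,r)$ if and only if there are sprinkled sites $v=v_0,\ldots,v_j$ in $B(v,r)$ such that $|v_{i+1}-v_i|\le R_{v_i}$ and $B(v_j,R_{v_j})$ contains a site outside $B(v,r)$. This condition is unchanged if each $R_w$ is replaced by $\min(R_w,2r)$, which is determined by the labels in $B(w,r)$. The first claim follows.

Let $b(r)$ be the supremum over $r$-cells of the probability of being bad, and let $r\ge32$. By \eqref{e:Rv}, off an event of probability $C(r/L)^{1/2}$ all sprinkled $w\in B(z,2r)$ have $R_w\le r/16$. In that case a chain as above contains a site $w$ with $r/2\le|w-v|\le9r/16$. The $(r/16)$-cells of $v$ and $w$ are then both bad. Their centers are more than $6r/16$ apart, so these events are independent. Hence
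\[
b(r)\le C_1(r/L)^{1/2}+C_1b(r/16)^2.
\]
For $r\le16$ we have $b(r)\le C(p-p_c)\le C_1(r/L)^{1/2}$ by \eqref{e:piv}, after increasing $C_1$. Induction gives $b(r)\le2C_1(r/L)^{1/2}$ as long as $4C_1^2(r/L)^{1/2}\le1$. For larger $r$ the claim is trivial.
\end{proof}

\begin{lemma}\label{l:surgery}
Let $\gamma$ be a $p$-open path from $x$ to $y$ which meets no bad $r$-cell. Let $Z$ be the union of the zones of its sprinkled sites. Then $\gamma\cup Z$ contains a $p$-open path from $x$ to $y$ made of three consecutive, possibly empty, parts $\gamma_1,\gamma_2,\gamma_3$, where $\gamma_2$ is critical, $\gamma_1\subset B(x,2r)$ and $\gamma_3\subset B(y,2r)$.
\end{lemma}

\begin{proof}
Start with $\gamma_1,\gamma_3$ empty and $\gamma_2$ the loop erasure of $\gamma$. We maintain three properties:
\begin{itemize}
\item the whole path is $p$-open and lies in $\gamma\cup Z$, and $\gamma_2$ is self-avoiding;
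\item if $\gamma_1$ is nonempty, then its last site $w$ is sprinkled and $\gamma_1\subset Z(w)$;
\item the same holds for $\gamma_3$ and its first site.
\end{itemize}
If $\gamma_2$ is neither empty nor critical, let $v$ be its site with the largest label. Then $v$ is sprinkled, $Z(v)\subset Z$, and the other sites of $\gamma_2$ lie in $\eta_v$.

If $v$ is the first site of $\gamma_2$, move it to $\gamma_1$. The previous last site $w$ of $\gamma_1$, if any, is adjacent to $v$, so $Z(w)\subset Z(v)$. Otherwise, if $v$ is the last site of $\gamma_2$, move it to $\gamma_3$. In the remaining case let $v^-$ and $v^+$ precede and follow $v$ on $\gamma_2$. Since $v$ is not $R_v$-important, there are two possibilities.

First, $v^-$ and $v^+$ may be connected in $\eta_v\cap B(v,R_v)$. Then replace $v$ by such a connection and erase the loops of $\gamma_2$.

Second, the component of one of them, say $v^-$, may lie in $B(v,R_v-1)$. It is then an entire cluster of $\eta_v$, so it contains the part of $\gamma_2$ before $v$. Move this part and $v$ to $\gamma_1$. The previous last site $w$ of $\gamma_1$, if any, lies in $B(v,R_v)$. So the new $\gamma_1$ lies in $Z(v)$. The case of $v^+$ is symmetric.

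Each step lowers the largest label on $\gamma_2$, and $\gamma\cup Z$ is finite, so the procedure stops. Every zone used lies in $Z(u)\subset B(u,r)$ for some sprinkled $u\in\gamma$. Hence $\gamma_1$ and $\gamma_3$ have diameter at most $2r$.
\end{proof}

\subsection{Moments of the shortcut cost}
Strong tail bounds for critical distances are proved in \cite{DMMY}. We need bounds throughout the near-critical window, and we derive them from Lemma \ref{l:tight}.

\begin{proposition}\label{p:mom}
For each $k\ge1$ there is $C_k$ such that $\|Y_t(z,r)\|_k\le C_kq(r)$ for $t\in\{p_c,p\}$, all $z\in\CC$ and all scales $r\le L$.
\end{proposition}

\begin{proof}
Assume $k\ge8$, fix $t$, and put $f(r):=\sup_z\|Y_t(z,r)\|_k/q(r)$. Let $M\ge16$ be a scale to be chosen, and suppose $M\le r\le L$. Put $r'=r/M$ and $I=r'\ZZ^2\cap B(z,3r)$, so that $|I|\le49M^2$. The disks $B(w,r')$, $w\in I$, cover $B(z,5r/2)$, and each $B(w,4r')$ lies in $B(z,4r)$. Lemma \ref{l:short}, applied in $\omega_t^{z,r}$, gives
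\begin{equation}\label{e:sub}
Y_t(z,r)\le\sum_{w\in I}Y_t(w,r')\le CX_1+|I|X_2,
\end{equation}
where
\[
X_1:=\max_{w\in I}Y_t(w,r'),\qquad X_2:=\max_{w,w'\in I,\ |w-w'|>8r'}\min\{Y_t(w,r'),Y_t(w',r')\}.
\]
The two costs in each minimum are independent, and $\min(x,y)^{2k}\le x^ky^k$. Therefore
\begin{equation}\label{e:X}
\max\{\|X_1\|_k,\|X_2\|_{2k}\}\le|I|^{1/k}f(r')q(r').
\end{equation}

Let $E$ be the event that $N(z,r)\le\sqrt M$, that no $r'$-cell in $I$ is bad, and that $\sum_{w\in I}Y_{p_c}(w,r')\le Kq(r)$, where $K$ is also to be chosen. We claim that
\begin{equation}\label{e:onE}
Y_t(z,r)\le\sqrt MKq(r)+C\sqrt MX_1\qquad\mbox{on }E.
\end{equation}
For $t=p_c$ this follows from \eqref{e:sub}. For $t=p$, take $\sigma$ as in the definition of $Y_p(z,r)$. We may assume that it is self-avoiding. At most $\max(N(z,r),1)\le\sqrt M$ of its maximal subpaths in $B(z,2r)$ meet $B(z,r)$. Apply Lemma \ref{l:surgery} at scale $r'$ to each of them. If a resulting critical part has diameter greater than $4r'$, use Lemma \ref{l:short} in $\omega_{p_c}$ to replace it by a path with at most $Kq(r)$ sites, all in $B(z,4r)$. The other new parts lie within $7r'$ of the endpoints of the subpaths. They are thus covered by $C\sqrt M$ disks $B(w,r')$ with $w\in I$. Applying Lemma \ref{l:short} in $\omega_p^{z,r}$ to these disks proves \eqref{e:onE}.

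Use \eqref{e:onE} on $E$ and \eqref{e:sub} on $E^c$. By \eqref{e:X}, H\"older's inequality and \eqref{e:q},
\[
f(r)\le\sqrt MK+CM^{-9/10}\big(M^{3/4}+M^3\PP(E^c)^{1/(2k)}\big)f(r/M).
\]
By \eqref{e:N} and Lemma \ref{l:bad},
\[
\PP(E^c)\le Ce^{-c\sqrt M}+CM^2(r/L)^{1/2}+\PP\Big(\sum_{w\in I}Y_{p_c}(w,r')>Kq(r)\Big).
\]
Given $M$, Lemma \ref{l:tight} lets us choose $K$ and $\delta>0$ so that the last two terms are at most $e^{-c\sqrt M}$ when $r\le\delta L$. For $M$ large enough we then have $f(r)\le\sqrt MK+\frac12f(r/M)$ for $M\le r\le\delta L$. Since $f(r)\le CM^2$ for $r<M$, it follows that $f$ is bounded on scales $r\le\max(1,\delta L)$, uniformly in $p$. Only boundedly many scales $r\le L$ remain, and \eqref{e:sub} covers them.
\end{proof}

\subsection{Stability of lengths}
Fix $a:=1/100$. For a scale $r$ with $\rho:=r/L\le1/16$, let $\cG(r)$ be the event that the following hold for every scale $r'\le r$ and every $r'$-cell $z\in B(0,2L/\rho)$, where $\rho':=r'/L$.
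\begin{enumerate}[(G1)]
\item The costs $Y_{p_c}(z,4r')$ and $Y_p(z,r')$ are at most $\rho'^{-a}q(r')$. The numbers $N(z,r')$ and $N(z,16r')$ are at most $\rho'^{-a}$.
\item Each critical path $\sigma$ meeting $z$ has $n_{r'}(\sigma)\le C(|\sigma|/q(r')+\log(1/\rho'))$.
\item Each connected set $A\ni z$ of $r'$-cells has at most $C(\rho'^{1/4}|A|+\log(1/\rho'))$ bad cells.
\item At most $810$ bad $r'$-cells have their centers in $B(z,10^6r')$.
\end{enumerate}
For given $r'$ and $z$, each property fails with probability at most $C\rho'^5$. For (G1), use Proposition \ref{p:mom} with $k=500$ and \eqref{e:N}. For (G2) and (G3), use Lemmas \ref{l:count}, \ref{l:animal} and \ref{l:bad} with $m=5\log(1/\rho')$. If (G4) fails, then ten cells of one residue class modulo $9$ are bad, and these events are independent. There are at most $C\rho'^{-4}$ choices of $z$. Summing over scales gives
\begin{equation}\label{e:G}
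\PP(\cG(r))\ge1-C\rho.
\end{equation}

\begin{lemma}\label{l:mod}
On $\cG(r)$, if $x,y\in B(0,L/\rho)$ are joined by a $p$-open path of diameter at most $r$, then $D_p(x,y)\le C\rho^{-a}q(r)$.
\end{lemma}

\begin{proof}
Let $d$ be the diameter. The case $d\le4$ is trivial. Otherwise choose the scale $r'$ with $4r'<d\le8r'$. The path is covered by boundedly many disks $B(z,r')$ with $z\in r'\ZZ^2$. Lemma \ref{l:short}, (G1) and \eqref{e:q} give $D_p(x,y)\le C\rho'^{-a}q(r')\le C\rho^{-a}q(r)$.
\end{proof}

\begin{proposition}\label{p:stab}
Suppose that $\rho$ is small enough and $\cG(r)$ holds. Let $\gamma\subset B(0,L/\rho)$ be a $p$-open path from $x$ to $y$ which meets no bad $r$-cell. Then there is a $p$-open path from $x$ to $y$ made of three consecutive, possibly empty, parts $\gamma_1,\sigma,\gamma_3$, where $\gamma_1\subset B(x,11r)$, $\gamma_3\subset B(y,11r)$, the part $\sigma$ is critical, and
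\[
|\sigma|\le(1+C\rho^{1/5})|\gamma|+C\rho^{-2a}q(r).
\]
\end{proposition}

\begin{proof}
Take $\gamma_1,\gamma_2,\gamma_3$ from Lemma \ref{l:surgery}. If $\diam\gamma_2\le8r$, add $\gamma_2$ to $\gamma_1$ and let $\sigma$ be empty. Assume from now on that $\diam\gamma_2>8r$.

For a sprinkled $u\in\gamma$, let $r'$ be the largest scale with $Z(u)\not\subset B(u,r')$. It exists because $R_u\ge2$, and $r'\le r/2$. The $r'$-cell $z$ of $u$ is bad, and $Z(u)\subset B(u,2r')\subset B(z,4r')$. These disks cover $\gamma_2\setminus\gamma$. Apply Lemma \ref{l:short} in $\omega_{p_c}$ to $\gamma_2$ and the pairs $(z,4r')$, and call the resulting path $\sigma$.

The set $H_{z,4r'}$ contributes to $\sigma$ only if $\sigma$ meets $B(z,16r')$. All such $r'$-cells $z$ belong to a connected set of at most $Cn_{r'}(\sigma)$ cells containing those met by $\sigma$. Hence (G1), (G3), (G2) and \eqref{e:q} give
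\begin{align*}
|\sigma|&\le|\gamma|+C\sum_{r'\le r/2}\rho'^{-a}q(r')\Big(\rho'^{1/4}\frac{|\sigma|}{q(r')}+\log\frac1{\rho'}\Big)\\
&\le|\gamma|+C\rho^{1/4-a}|\sigma|+C\rho^{-2a}q(r).
\end{align*}
For small $\rho$, the middle term can be moved to the left side.
\end{proof}

\begin{corollary}\label{c:count}
There is $\delta>0$ such that Lemma \ref{l:count} applies with $t=p$ at every scale $R\in[\sqrt L,\delta L]$. Moreover, for $z\in\CC$ and $m\ge1$, with probability at least $1-Ce^{-m}$ every $p$-open path $\gamma$ meeting $B(z,L)$ satisfies
\begin{equation}\label{e:escape}
\diam\gamma\le CL\big(|\gamma|/q(L)+m\big).
\end{equation}
\end{corollary}

\begin{proof}
We bound the probability that $(z,R)$ is $p$-fast. By translation we may assume $|z|\le1$. Choose the scale $r$ with $(R/L)^{10/9}\le\rho=r/L<2(R/L)^{10/9}$. Then $R/r$ has order $\rho^{-1/10}$. A bad $r$-cell meets $B(z,4R)$ with probability at most $C\rho^{1/2-1/5}$. So for small $\delta$, with probability at least $1-\epsilon_0$ there is no such cell, $\cG(r)$ holds, and the event used to define $s_0$ holds with $n=R$.

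On this event, let $\gamma\subset B(z,4R)$ be a $p$-open path with endpoints at least $R$ apart. The critical path $\sigma$ of Proposition \ref{p:stab} starts in $B(z,5R)$ and has endpoints at least $R/2$ apart. By \eqref{e:q},
\[
4s_0q(R)<|\sigma|\le2|\gamma|+C\rho^{9/100-2a}q(R).
\]
For small $\delta$ this gives $|\gamma|>s_0q(R)$, so $(z,R)$ is not $p$-fast. To get \eqref{e:escape}, apply Lemma \ref{l:count} at the scale $R\in(\delta L/2,\delta L]$ and use \eqref{e:q}.
\end{proof}

\section{Proof of Theorem \ref{t:limit}}\label{s:limit}
By compactness, every sequence $p_n\downarrow p_c$ has a subsequence along which, with $L_n=L(p_n)$,
\[
(L_n^{-1}\omega_{p_c},\ L_n^{-1}\omega_{p_n},\ \cS_{p_c,L_n},\ \cS_{p_n,L_n})\longrightarrow(\omega^0,\omega,\cS^0,\cS)
\]
in law. Fix such a subsequence. By Skorokhod's theorem we may assume that the convergence is almost sure, with a separate family of labels for each $n$. Corollary \ref{c:crit}(iv) gives $\cS^0=\Psi(\omega^0)$, and clearly $\cS^0\subset\cS$.

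In this section $\rho$ ranges over small negative powers of two, and $r_n$ is the scale with $\rho L_n\le r_n<2\rho L_n$. By Corollary \ref{c:crit}(iii),
\begin{equation}\label{e:ratio}
c\rho^\beta\le q(r_n)/q(L_n)\le C\rho^\beta\qquad\mbox{for all large }n.
\end{equation}
We use the following consequence of Fatou's lemma and the Borel--Cantelli lemma.
\begin{itemize}
\item[($*$)] If $\limsup_n\PP(E_{n,\rho}^c)=O(\rho)$, then a.s., for every small enough $\rho$, the event $E_{n,\rho}$ holds for infinitely many $n$.
\end{itemize}
By \eqref{e:G}, this applies to $\cG(r_n)$.

Two open paths that end at the same point in the limit need not be connected near that point. The first lemma shows that this does not happen on a fixed circle.

\begin{lemma}\label{l:glue}
Let $\Sigma$ be a deterministic circle. Almost surely, whenever $z\in\Sigma$ and $(x,z,s),(z,y,t)\in\cS$, we have $(x,y,s+t)\in\cS$.
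\end{lemma}

\begin{proof}
Given $\rho$, take an $\epsilon$-net of $\Sigma$ with $O(1/\epsilon)$ points. In the rescaled configuration, four alternating arms from radius $2\epsilon$ to radius $\rho/4$ occur around some net point with probability $O(\epsilon^{-1}(\epsilon/\rho)^{9/8})$, by \eqref{e:four}. Choose $\epsilon$ so that this is at most $\rho$. By ($*$), for all small $\rho$ there are infinitely many $n$ for which there are no such arms and $\cG(r_n)$ holds.

We may assume $x\ne z\ne y$ and $\rho<\min(|x-z|,|y-z|)$. Approximate the two triples by $p_n$-open paths, and let $w$ be a net point within $\epsilon$ of $z$. For large $n$, both rescaled paths have an endpoint in $B(w,2\epsilon)$ and leave $B(w,\rho/4)$. In the absence of four arms, these endpoints are connected inside $B(w,\rho/4)$. By Lemma \ref{l:mod} and \eqref{e:ratio}, their chemical distance is at most $C\rho^{\beta-a}q(L_n)$. Thus $(x,y,s+t+C\rho^{\beta-a})\in\cS$. Let $\rho\to0$ and use that $\cS$ is closed.
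\end{proof}

A \textbf{chord} of a closed disk $\Delta$ is a pair $x,y\in\partial\Delta$ such that either $x=y$, or $\omega$ contains the quad $\Delta$ with opposite sides $I,J$ for all disjoint closed arcs $I,J$ having $x,y$ in their respective interiors. This notion depends only on $\omega$.

\begin{lemma}\label{l:chord}
Almost surely, for all small $\rho$, every chord $(x,y)$ of a disk $\Delta\subset B(0,1/(4\rho))$ of radius at most $\rho/4$ satisfies $(x,y,C\rho^{\beta-a})\in\cS$.
\end{lemma}

\begin{proof}
The case $x=y$ is clear. Otherwise let $\epsilon<\rho/4$. By convergence in $\mathcal H$, for all large $n$ a rescaled $p_n$-open path joins $B(x,\epsilon)$ to $B(y,\epsilon)$ within distance $\epsilon$ of $\Delta$. Apply Lemma \ref{l:mod} and \eqref{e:ratio} along the indices for which $\cG(r_n)$ holds, and then let $\epsilon\to0$.
\end{proof}

Call a disk \textbf{rational} if its radius and the coordinates of its center are rational.

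\begin{lemma}\label{l:dec}
Fix $K\ge1$. Almost surely, for all small $\rho$ and every $(x,y,t)\in\cS$ with $|x|,t\le K$, there are $j\le C_K\rho^{1/4-a-\beta}$, points $z_0,\ldots,z_{2j+1}$ and numbers $t_0,\ldots,t_j$ such that:
\begin{enumerate}[(i)]
\item $|z_0-x|\le C\rho$ and $|z_{2j+1}-y|\le C\rho$;
\item $(z_{2i},z_{2i+1},t_i)\in\cS^0$ for $0\le i\le j$, and $\sum_it_i\le t+C_K\rho^{1/5}$;
\item for $1\le i\le j$, the pair $(z_{2i-1},z_{2i})$ is a chord of a rational disk in $B(0,2\rho^{-1/2})$ of radius at most $2^{18}\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $p,L,r$ for $p_n,L_n,r_n$. Consider the event that $\cG(r)$ holds and that every $p$-open path $\gamma$ meeting $B(0,2KL)$ with $|\gamma|\le2Kq(L)$ satisfies
\[
\gamma\subset B(0,\rho^{-1/2}L)\qquad\mbox{and}\qquad n_r(\gamma)\le C_K\rho^{-\beta}.
\]
By Corollary \ref{c:count} with $m=3\log(1/\rho)$ and \eqref{e:ratio}, it fails with probability at most $C_K\rho$ for small $\rho$ and large $n$. By ($*$) we may restrict to indices $n$ for which it holds. Choose geodesics $\gamma=\gamma^{(n)}$ whose rescaled endpoints tend to $x$ and $y$, with $|\gamma|\le(t+o(1))q(L)$.

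\textbf{Step 1.} (Making the path critical away from bad cells.) Let $F$ consist of the bad $r$-cells met by $\gamma$ and the cells of its two endpoints. By (G3), $|F|\le C_K\rho^{1/4-\beta}$.

Consider the maximal subpaths of $\gamma$ avoiding the cells in $F$. Their endpoints lie in $\bigcup_{z\in F}B(z,r)$. Those not contained in $\bigcup_{z\in F}B(z,2r)$ number at most $\sum_{z\in F}N(z,r)\le\rho^{-a}|F|$. Replace each of them using Proposition \ref{p:stab}, and erase loops. We obtain a self-avoiding $p$-open path $\gamma'$ with the same endpoints. All its sites outside $G:=\bigcup_{z\in F}B(z,12r)$ are critical. By \eqref{e:ratio} and $1/4-3a\ge1/5$, their number is at most
\begin{equation}\label{e:total}
(1+C\rho^{1/5})|\gamma|+C\rho^{-3a}|F|q(r)\le|\gamma|+C_K\rho^{1/5}q(L).
\end{equation}

\textbf{Step 2.} (Covering by disjoint disks.) Pass to a subsequence along which $|F|$ is constant and the points of $F/L$ converge. Place a disk of radius $100\rho$ around each limit point, counted with multiplicity. As long as two disks meet, replace them by a disk which contains both and whose radius is the sum of their radii.

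A disk formed from between $1001$ and $2000$ original disks would have radius at most $2\cdot10^5\rho$ and contain more than $1000$ limit points, contrary to (G4). So all final radii are at most $10^5\rho$. Enlarge the final disks slightly to disjoint rational disks $\Delta$. For large $n$, each $B(z,40r)$ with $z\in F$ lies in some $L\Delta$.

\textbf{Step 3.} (Taking the limit.) View $\gamma'$ as a polygonal curve. A \emph{passage} is a maximal subcurve in one of the disks $L\Delta$ which contains a site of $G$. The first and last passages contain the endpoints of $\gamma'$. If they coincide, take $j=0$, $z_0=z_1=x$ and $t_0=0$.

Otherwise, each intermediate passage joins two boundary points of its disk and contains a path counted by $N(z,16r)$ for some $z\in F$. So the number $j$ of intermediate passages is at most $\rho^{-a}|F|$. Along a further subsequence, $j$ and the disks visited are constant. We may also assume that the $j+1$ pieces between passages have convergent rescaled endpoints and convergent normalized lengths. Call the limits $z_{2i},z_{2i+1}$ and $t_i$.

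Property (i) is clear. The pieces contain no site of $G$, so they are critical and \eqref{e:total} gives (ii). A quad crossed for infinitely many $n$ belongs to $\omega$, which gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:limit}]
Let $(\widehat\omega^0,\widehat\omega,\widehat\cS^0,\widehat\cS)$ be the image of any other subsequential limit under any rotation. By Theorem \ref{t:GPS}, the two limits can be coupled so that $(\widehat\omega^0,\widehat\omega)=(\omega^0,\omega)$. They then have the same chords. By Corollary \ref{c:crit}(iv), $\cS^0=\Psi(\omega^0)=\widehat\cS^0\subset\widehat\cS$. Lemmas \ref{l:glue} and \ref{l:chord} hold for the rotated limit, the former simultaneously for the boundaries of all rational disks.

Let $(x,y,t)\in\cS$, choose an integer $K\ge\max(|x|,t,1)$, and decompose the triple by Lemma \ref{l:dec}. Lemma \ref{l:chord}, with $2^{20}\rho$ in place of $\rho$, gives $(z_{2i-1},z_{2i},C\rho^{\beta-a})\in\widehat\cS$. Applying Lemma \ref{l:glue} at $z_1,\ldots,z_{2j}$ yields
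\[
\big(z_0,\ z_{2j+1},\ t+C_K\rho^{1/5}+C_K\rho^{1/4-2a}\big)\in\widehat\cS.
\]
Letting $\rho\to0$ gives $(x,y,t)\in\widehat\cS$. So $\cS\subset\widehat\cS$, and by symmetry $\cS=\widehat\cS$ a.s. Hence the subsequential limit law is unique and rotationally invariant.

Finally, if $(x,y,0)\in\cS$, then Corollary \ref{c:count} and ($*$) show that for all small $\rho$, infinitely many of the approximating paths meet at most $C\log(1/\rho)$ cells of scale $r_n$. Thus $|x-y|\le C\rho\log(1/\rho)$, and $x=y$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}
For $x,y\in V$ and $\ell\ge1$, put
\[
\tau_p(x,y):=\frac{D_p(\widetilde{Lx},\widetilde{Ly})}{q(L)},\qquad
\Osc_p(x,\ell):=\max_{v\in\Cinf\cap B(Lx,\ell L)}\frac{D_p(\widetilde{Lx},v)}{q(L)},
\]
where the maximum of the empty set is zero. Since $L$ is an integer, $\tau_p$ is stationary under translations of $V$. The norm $m_p:=L\mu_p/q(L)$ satisfies
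\begin{equation}\label{e:inf}
m_p(x)=\inf_{k\ge1}\EE\tau_p(0,kx)/k\qquad(x\in V).
\end{equation}
Applying \eqref{e:escape} to long geodesics from $\widetilde0$ shows that $m_p(x)\ge c|x|$.

\begin{lemma}\label{l:osc}
We have $\|\tau_p(x,y)\|_4\le C|x-y|$ and $\|\Osc_p(x,\ell)\|_4\le C\ell$.
\end{lemma}

\begin{proof}
Take $x=0$. Let $J$ be the least $j\ge1$ for which $\cO(0,jL)$ and $\cO(0,4jL)$ both hold. By \eqref{e:O}, $J$ has exponential tails uniformly in $p$. For $|y|\le1$, the site $\widetilde{Ly}$ lies in $B(0,4JL)$. Any two sites of $\Cinf\cap B(0,4JL)$ are connected inside $B(0,8JL)$. Let $r$ be the scale in $(L/2,L]$. By Lemma \ref{l:short}, their chemical distance is at most the sum of $Y_p(z,r)$ over $z\in r\ZZ^2\cap B(0,9JL)$. By Proposition \ref{p:mom} and the Cauchy--Schwarz inequality, the fourth moment of this sum is at most
\[
\sum_j\PP(J=j)^{1/2}(Cj^2q(L))^4\le Cq(L)^4.
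\]
This proves the claims for $|y|=1$ and for $\ell=1$. The first claim follows in general by the triangle inequality.

For $y\in V\cap B(0,\ell+1)$, let $y_i$ be a nearest point of $2^iV$ to $y$. Then $y_0=y$, and $y_i=0$ once $2^i>4\ell$. For smaller $i$ there are at most $C(\ell/2^i)^2$ possible pairs $(y_i,y_{i+1})$, each at distance at most $C2^i$. Hence
\[
\big\|\max_y\tau_p(0,y)\big\|_4\le C\sum_{2^i\le4\ell}(\ell/2^i)^{1/2}2^i\le C\ell.
\]
Also $\|\max_y\Osc_p(y,1)\|_4\le C\ell^{1/2}$. The sum of these two maxima bounds $\Osc_p(0,\ell)$.
\end{proof}

Every sequence $p_n\downarrow p_c$ has a subsequence along which $g(x):=\lim_n\EE\tau_{p_n}(0,x)$ exists for all $x\in V$. Fix such a subsequence. The function $g$ is symmetric and subadditive, with $c|x|\le g(x)\le C|x|$. Therefore
\[
\varphi(x):=\lim_{k\to\infty}g(kx)/k=\inf_kg(kx)/k
\]
extends to a norm on $\CC$ with the same bounds. In the next two lemmas $p=p_n$.

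\begin{lemma}\label{l:shape}
For every $\epsilon>0$,
\[
\lim_{h\to\infty}\limsup_{n\to\infty}\PP\Big(\exists\,v,w\in\Cinf\cap B(0,hL):\ \Big|\frac{D_p(v,w)}{q(L)}-\frac{\varphi(w-v)}{L}\Big|>\epsilon h\Big)=0.
\]
\end{lemma}

\begin{proof}
Fix $x\in V$. Define a local version of $\tau_p(0,x)$ by using only paths in $B(0,\ell L)$, and by replacing $\Cinf$ with the set of sites connected in this disk to the complement of $B(0,\ell L-1)$. On $\cO(0,\ell L/3)$ this set agrees with $\Cinf$ in $B(0,\ell L/3)$. The variables $\widetilde0/L$, $\widetilde{Lx}/L$ and $\tau_p(0,x)$ are tight. So by \eqref{e:O} and \eqref{e:escape}, the local version equals $\tau_p(0,x)$ with probability tending to one as $\ell\to\infty$, uniformly in $p$.

Local versions in disjoint disks are independent. By truncation and Lemma \ref{l:osc}, the covariance of $\tau_p(0,x)$ and $\tau_p(ix,(i+1)x)$ therefore tends to zero as $i\to\infty$, uniformly in $p$. Since $\tau_p(0,kx)\le\sum_{i<k}\tau_p(ix,(i+1)x)$, we get
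\[
\lim_{k\to\infty}\sup_p\EE\big(\tau_p(0,kx)/k-\EE\tau_p(0,x)\big)_+=0.
\]
Apply this to $jx$, where $g(jx)/j$ is close to $\varphi(x)$, and bound the remainder by Lemma \ref{l:osc}. This gives $\lim_k\limsup_n\EE(\tau_p(0,kx)/k-\varphi(x))_+=0$. On the other hand, $\lim_n\EE\tau_p(0,kx)/k\ge\varphi(x)$ for each $k$. Thus
\begin{equation}\label{e:lln}
\lim_{k\to\infty}\limsup_{n\to\infty}\EE\big|\tau_p(0,kx)/k-\varphi(x)\big|=0.
\end{equation}

Now fix a large integer $J$ and put $k=\lceil h/J\rceil$. Each point of $B(0,hL)$ is within $kL$ of a point $kLx$ with $x\in V\cap B(0,J+1)$. By stationarity, \eqref{e:lln} controls $\tau_p(kx,ky)$ for the finitely many pairs of such $x,y$. By Lemma \ref{l:osc}, for $h\ge J$ the probability that some $\Osc_p(kx,k)$ exceeds $\epsilon h/4$ is at most $CJ^2(\epsilon J)^{-4}$. Moving $v$ and $w$ to these points changes $\varphi(w-v)/L$ by at most $Ch/J$. The lemma follows on letting $J\to\infty$.
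\end{proof}

\begin{lemma}\label{l:cont}
The norms $m_{p_n}$ converge to $\varphi$, uniformly on the unit circle.
\end{lemma}

\begin{proof}
These norms are uniformly Lipschitz, so it suffices to treat a fixed $x\in V$. By \eqref{e:inf}, $\limsup_nm_{p_n}(x)\le\varphi(x)$.

For the reverse bound, fix a small $\epsilon>0$ and put $R=hL$. Mark an $R$-cell $z$ if $B(z,3R)$ contains a $p$-open path from some $v$ to some $w$, with $|w-v|\ge R$, having fewer than $(1-\epsilon)\varphi(w-v)q(L)/L$ steps. Such a path lies in $\Cinf$ unless one of boundedly many events $\cO(z',R/4)$ fails. By \eqref{e:O} and Lemma \ref{l:shape}, we can fix $h$ so that for all large $n$ each cell is marked with probability at most $\epsilon$. Fix such an $n$. Almost surely, the conclusion of Lemma \ref{l:animal} holds for the cell of $\widetilde0$ with some finite $m$.

Take a geodesic from $v_0=\widetilde0$ to $\widetilde{kLx}$ and choose sites $v_1,v_2,\ldots$ along it as follows. If the cell of $v_i$ is marked, let $v_{i+1}$ be the site after the last visit to that cell. If it is not marked, let $v_{i+1}$ be the first later site at distance at least $R$ from $v_i$. When the required site does not exist, make one final move to the endpoint. Every move has Euclidean length at most $2R$.

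Let $j_1$ and $j_2$ count the moves of the two kinds, excluding the final move. A move of the second kind takes at least $(1-\epsilon)\varphi(v_{i+1}-v_i)q(L)/L\ge chq(L)$ steps. Writing $\tau=\tau_p(0,kx)$, we obtain $j_2\le C\tau/h$ and
\[
\tau\ge(1-\epsilon)\varphi(\widetilde{kLx}-\widetilde0)/L-Ch(j_1+1).
\]
The moves of the first kind start in distinct marked cells. The cells of all the $v_i$ lie in a connected set of at most $C(j_1+j_2+1)$ cells. Hence $j_1\le C\sqrt\epsilon\,(j_1+j_2+1)+Cm$. For small $\epsilon$ this gives $hj_1\le C\sqrt\epsilon\,\tau+Chm$. Dividing by $k$ and letting $k\to\infty$, we get
\[
(1+C\sqrt\epsilon)\,m_{p_n}(x)\ge(1-\epsilon)\varphi(x).
\]
Let $n\to\infty$ and then $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We show that $\varphi$ can be read off from the law of the limit $\cS$ in Theorem \ref{t:limit}. Fix a small $\epsilon>0$. For $|u|=1$ and $s>0$, let
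\[
Q_h(u,s):=B(0,\epsilon h)\times B(hu,\epsilon h)\times[0,sh].
\]
This compact set lies in the relatively open set
\[
Q'_h(u,s):=\{(x,y,t):|x|<2\epsilon h,\ |y-hu|<2\epsilon h,\ t<(s+\epsilon)h\}.
\]
By \eqref{e:O}, two things hold with probability tending to one as $h\to\infty$, uniformly in $p$. Both $B(0,\epsilon hL)$ and $B(hLu,\epsilon hL)$ meet $\Cinf$. Every $p$-open path from $B(0,2\epsilon hL)$ to $B(hLu,2\epsilon hL)$ lies in $\Cinf$.

Combine this with Lemma \ref{l:shape}, letting first $n$ and then $h$ tend to infinity. For an absolute constant $C_1$, the set $\cS_{p_n,L_n}$ meets $Q_h(u,s)$ with probability tending to one if $s\ge\varphi(u)+C_1\epsilon$. It meets $Q_h'(u,s)$ with probability tending to zero if $s\le\varphi(u)-C_1\epsilon$. In the Fell topology, meeting a compact set is a closed condition and meeting an open set is an open condition. The portmanteau theorem therefore gives
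\[
\lim_{h\to\infty}\PP\big(\cS\cap Q_h(u,s)\ne\emptyset\big)=
\begin{cases}
1&\mbox{if }s\ge\varphi(u)+C_1\epsilon,\\
0&\mbox{if }s\le\varphi(u)-C_1\epsilon.
\end{cases}
\]
By Theorem \ref{t:limit}, the probability on the left depends neither on $u$ nor on the subsequence used to define $\varphi$. Since $\epsilon$ is arbitrary, $\varphi(u)$ equals one constant $\nu\in(0,\infty)$ for all unit vectors and all such subsequences.

By Lemma \ref{l:cont}, $m_p(u)\to\nu$ uniformly in $|u|=1$ as $p\downarrow p_c$. The set $\frac{q(L)}L\mathcal B_p$ is the unit ball of $m_p$, so it converges to $B(0,1/\nu)$. Finally,
\[
\mu_p(u)=(\nu+o(1))\frac{q(L)}{L}=L^{\beta-1+o(1)}=(p-p_c)^{-\frac43(\beta-1)+o(1)}.\qedhere
\]
\end{proof}

\end{document}
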